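# Paley–Wiener theorems for the generalized Fourier transform

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Fix a connected commutative complex algebraic group $G$, with maximal torus $T$, vector part $U$ and abelian quotient $A$. Laumon's main theorem ([La] (6.3.3)), applied to the $1$-motive $[\widehat G\to G]$, assembles the de Rham cohomologies of the twists of a $\mathcal D_G$-module into an equivalence
$$\mathcal F:D^b_{\rm coh}(\mathcal D_G)\xrightarrow{\ \sim\ }D^b_{\rm coh}(G^\natural).$$
It does not say what becomes of the subcategories $D^b_{\rm rh}\subset D^b_{\rm h}$. Our problem is to recognize on $\mathcal F(M)$ that $M$ is holonomic, or regular holonomic. The dimensions of the twisted cohomology groups are not enough for this (4.1.3).

The group $G'$ underlying $G^\natural$ is a family of copies of the universal vector extension $A^\natural$, parametrized by $\mathfrak t^*\times\mathfrak u^*$. It has a compactification whose boundary is a family of copies of the dual abelian variety. Using conditions along this boundary, we strengthen Laumon's equivalence as follows.

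* **For every $G$**, a coherent complex $M$ is holonomic if and only if $\mathcal F(M)$ is *constructible* (4.1.2). This asks for $\mathcal O$-coherence over suitable strata of $\mathfrak t^*\times\mathfrak u^*$, and for local freeness and semistability at infinity along linear strata of the fibres.
* **For $G$ semi-abelian**, a holonomic $M$ is regular if and only if $\mathcal F(M)$ is *polystable at infinity* along every translate of the dual of a quotient of $G$ (5.1.1). On a torus, a single condition at infinity decides whether a rational difference system is the Mellin transform of a regular module (5.3.1).
* **For $G$ a vector group**, a holonomic $M$ is regular if and only if $\mathcal F(M)$ is of exponential type on every line through the origin and has regular nearby cycles on the blow-up of the origin (6.1.1).

The last two results combine into a regularity criterion for every $G$ (6.2.1). When $U$ and $G/U$ are both non-zero, it passes through the partial transform along $U$; in that case we do not obtain conditions local on $G'$. Working over $\mathbb C$ loses nothing, since a coherent complex over a field of characteristic zero descends to a subfield that embeds in $\mathbb C$.

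Section 1 gathers known results, and section 2 compares good filtrations with lattices at infinity. Holonomy is treated in sections 3 and 4, regularity in sections 5 and 6. Abelian varieties serve as the starting point, and most of the work concerns the linear part of $G$.

Laumon's theorem has been extended to other groups and bases ([Pol], [Ar-Mu]). The present problem was posed for abelian varieties in [Po-Sc] 27.1 and [Sc] §6. Schnell proved strong necessary conditions and conjectured a hyperkähler answer; our conditions are algebraic, and we do not address that metric formulation. Related uses of the boundary and of the Gauss map occur in [BZ-Ne] and [Kr2]. Generic vanishing beyond abelian varieties is due to [Ga-Lo], [Kr1] and [Ri]. For tori we build on [Lo-Sa] and [Sa1]. For vector groups, the case of one variable is in Malgrange's book [Ma], and necessary conditions in several variables are in [Sa2] and [It-Ta].

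## 1. Fourier transforms and holonomic modules: recollections

(1.1) Restrictions and tensor products of complexes are derived. We write $H^i(G,M)$ and $H^i_c(G,M)$ for algebraic de Rham cohomology, the de Rham complex being in degrees $[-\dim G,0]$. *Regular* includes regularity at infinity. A *constituent* of a holonomic complex is a simple subquotient of a cohomology module. *Very general* means outside countably many proper closed subvarieties. The usual formalism of holonomic modules [HTT] is used freely.

Put $L=T\times U$ and $R=\mathcal O(\mathfrak l^*)$. Let $\pi:G\to A$ be the projection, $X$ the character group of $T$, and $A'$ the dual of $A$. The dual of $[\widehat G\to G]$ is
$$G^\natural=[X\times\widehat{\mathfrak u^*}\to G'],\qquad G'=(A^\natural\times\mathfrak g^*)/\mathfrak a^*.$$
A module on $G^\natural$ is an equivariant quasi-coherent sheaf on $G'$. A point $\chi=(\alpha,\omega)$ of $G'$ defines the connection $\pi^*\alpha\otimes(\mathcal O,d+\omega)$, again denoted by $\chi$. We normalize $\mathcal F$ so that the fibre of $\mathcal F(M)$ at $\chi$ computes $H^*(G,M\otimes\chi)$.

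**THEOREM (1.1.1)** ([La] (6.3.3), §3, (2.4.1); also [Ro] for $G=A$). —

(i) *The functor $\mathcal F$ is an equivalence and takes convolution to tensor product. For a homomorphism $q:G\to Q$, the transform of $q_+(M\otimes\chi)$ is the restriction of $\mathcal F(M)$ along $\chi+q':Q'\to G'$, and $q^!$ corresponds, up to shift, to direct image by $q^\natural$.*

(ii) *For $G=A$, the equivalence holds over any noetherian $\mathbb C$-scheme, for both quasi-coherent and coherent complexes, compatibly with base change.*

(iii) *$H^0(A^\natural,\mathcal O)=\mathbb C$.*

A complement to $\mathfrak a^*$ in $\mathfrak g^*$ identifies $G'$ with $A^\natural\times\mathfrak l^*$. It also identifies the sheaf $\mathcal B\subset\pi_*\mathcal D_G$ of $L$-invariant operators with $\mathcal D_A\otimes R$. The de Rham complex along $\pi$ of the universal twist of $M$ is a Koszul resolution of $\pi_*M$. Hence, up to harmless signs:

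(1.1.2) *As a complex of $\mathcal O$-modules, $\mathcal F(M)$ is the transform of the $\mathcal B$-complex $\pi_*M$ relative to the base $\mathfrak l^*$.*

The fibre of $\pi_*M$ at $y\in\mathfrak l^*$ is $\pi_+(M\otimes y)$, and this remains true after extending the ground field. So for a holonomic module $N$ and $K={\rm Frac}\,R$, the generic fibre $N_K=\pi_*N\otimes_RK$ is holonomic on $A_K$.

(1.2) A *linear subvariety* of $A^\natural$ is a translate of $(A/B)^\natural$, where $B$ is an abelian subvariety.

**THEOREM (1.2.1)** ([Sc] 2.2, 4.1, 5.2). — *Let $M\in D^b_{\rm h}(\mathcal D_A)$.*

(i) *The loci $\{\chi:\dim H^i(A,M\otimes\chi)\ge m\}$ are finite unions of linear subvarieties.*

(ii) *$M$ is a module if and only if, for $m=1$ and all $i$, they have codimension at least $2|i|$.*

(iii) *A simple holonomic module of Euler characteristic zero is a twist of an inverse image from $A/B$, for some $B\ne0$.*

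**THEOREM (1.2.2)** ([Kr1], [Ri]; see [Pod] §2). — *Let $G$ be semi-abelian and $N$ a holonomic module. For very general $\chi$, the maps $H^i_c(G,N\otimes\chi)\to H^i(G,N\otimes\chi)$ are bijective, and these groups vanish for $i\ne0$. Let $r(N)$ be the dimension of $H^0$, and call $N$ negligible if $r(N)=0$. The quotient $\mathcal T(G)$ of holonomic modules by negligible ones is a rigid abelian tensor category under convolution, with dual $N^\vee=[-1]^*\mathbb DN$.*

(1.3) We need three more facts. The dimension of a module, that is, of its characteristic variety, may be computed on affine opens as a Gelfand–Kirillov dimension.

(1.3.1) (Gabber–Kashiwara; [Bj] Appendix IV.) Let $N$ be a coherent module on a smooth variety of dimension $n$, and $N_h$ its largest holonomic submodule. Then $N/N_h$ has a finite filtration whose graded pieces embed in the ${\rm Ext}^j({\rm Ext}^j(N,\mathcal D),\mathcal D)$ with $j<n$. Every component of the characteristic variety of $N/N_h$ has dimension $>n$.

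(1.3.2) ([Ka-Ka] 1.1.16, 5.1.11.) A holonomic module is regular at finite distance if, for some good filtration, ${\rm gr}\,N$ is killed by the ideal of the characteristic variety at the generic point of each component. Conversely, a regular module has a global good filtration with this property. By GAGA on a compactification, this filtration can be taken algebraic.

(1.3.3) For $N$ holonomic, the Riemann–Hilbert correspondence gives a regular module $N_r$ with ${\rm DR}^{\rm an}N_r\cong{\rm DR}^{\rm an}N$. By Kashiwara's index theorem, $N$ and $N_r$ have the same characteristic cycle.

## 2. Lattices at infinity

(2.1) In this section $G\neq 0$ is semi-abelian. The $\mathfrak g^*$-torsor $G'\to A'$ has a projective completion $\overline G{}'$ with boundary $\partial=A'\times\mathbb P$, where $\mathbb P$ is the space of lines in $\mathfrak g^*$. Translations of $G'$ extend to $\overline G{}'$.

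Let $\eta$ be the generic point of $\mathbb P$. The bundle $\mathcal O(\partial)$ is trivial on $A'_\eta$. Write $\mathcal O_\infty$ for the sheaf-theoretic restriction of $\mathcal O_{\overline G{}'}$ to $A'_\eta$. For a quasi-coherent complex $F$ on $G'$, the same restriction of its direct image is a complex $F_\infty$ of $\mathcal O_\infty(*\partial)$-modules.

Laumon's equivalence for $[0\to G]$ over $\mathbb C(\eta)$ sends a sheaf $C$ of finite length on $G_\eta$ to the Mukai transform of $\pi_*C$, an $X$-equivariant vector bundle on $A'_\eta$. We call these bundles *homogeneous*. Over the algebraic closure, they are the iterated extensions of equivariant line bundles in ${\rm Pic}^0$. The direct sums of such line bundles correspond to semisimple $C$.

**DEFINITION (2.1.1).** — *A lattice of a module $E$ on $G^\natural$ is an $X$-stable, locally free $\mathcal O_\infty$-submodule $\mathcal L$ of finite rank which generates $E_\infty$. The module $E$ is semistable at infinity if it has a lattice whose reduction $\mathcal L/\mathcal L(-\partial)$ is homogeneous. It is polystable at infinity if this reduction can be taken to be the transform of a semisimple sheaf of finite length.*

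Both conditions are invariant under translation. For $G=0$ they are empty.

(2.2) Filter $\mathcal B$ by order, and let $\mathcal R=\bigoplus F_i\mathcal B\,z^i$. Use the universal line bundle with $z$-connection as kernel, as in [Sc] §§10–12, with parameters in $\mathfrak l^*$. This attaches to a graded $\mathcal R$-module $P$ a complex $\overline{\mathcal F}(P)$ on $\overline G{}'$, coherent if $P$ is. Its restriction to $G'$ is the transform of $P/(z-1)$. Its restriction to $\partial$ is the Mukai transform, relative to $\mathbb P$, of the derived reduction of $P$ modulo $z$.

A good filtration on a coherent $\mathcal D_G$-module $N$ defines a coherent sheaf ${\rm gr}_\eta N$ on $G_\eta$. For $N$ holonomic it has finite length. Its dimension $d(N)$ over $\mathbb C(\eta)$ is then the degree of the characteristic cycle over $\mathfrak g^*$.

**PROPOSITION (2.2.1).** — *Let $N$ be a holonomic module and $E=\mathcal H^0\mathcal F(N)$.*

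(i) *$\mathcal F(N)_\infty$ is locally free of rank $r(N)$, in degree $0$, and $d(N)\le r(N)$.*

(ii) *$E$ is semistable at infinity if and only if $d(N)=r(N)$. This always holds when $G=A$.*

(iii) *$E$ is polystable at infinity if and only if $d(N)=r(N)$ and ${\rm gr}_\eta N$ is semisimple for some good filtration.*

*Proof:* Call a coherent graded $\mathcal R$-module $P$ *small* if it has no $z$-torsion and $P/(z-1)$ has dimension at most $\dim G$. Then $P/z$ has finite support over $\eta$. By Nakayama's lemma, $\overline{\mathcal F}(P)$ defines a locally free $\mathcal O_\infty$-module $\mathcal L(P)$ in degree $0$. The functor $\mathcal L$ preserves surjections of small modules, whose kernels are small. It preserves injections, whose cokernels are small modulo $z$-torsion.

Let $\widetilde N$ be the Rees module of a good filtration, and write $\pi_*\mathcal O_G=\bigoplus_{\gamma\in X}\mathcal O_\gamma$. Choose a coherent graded $\mathcal R$-submodule $P_0\subset\pi_*\widetilde N$ which generates $N_K$ and generates $\pi_*\widetilde N$ under the $\mathcal O_\gamma$. Since $N$ is holonomic, the modules $P_j=\sum_{|\gamma|\le j}\mathcal O_\gamma P_0$ are small.

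Non-zero elements of $R$ are invertible in $\mathcal O_\infty(*\partial)$, so $\mathcal F(N)_\infty=\mathcal L(P_0)(*\partial)$. Tensoring with $\mathcal O_\gamma$ corresponds to translation by $\gamma$. Hence
$$\mathcal L(\widetilde N):=\bigcup_j\mathcal L(P_j)=\sum_{\gamma\in X}\gamma\,\mathcal L(P_0)\subset E_\infty,$$
and the reduction of this module is the transform of ${\rm gr}_\eta N$.

At the generic point of $\partial$ we thus have a torsion-free module of rank $r(N)$ over a discrete valuation ring, with reduction of dimension $d(N)$. A lift of a basis of the reduction spans a free submodule with torsion-free quotient. So $d(N)\le r(N)$, with equality exactly when the module is finitely generated. In that case the increasing sequence of bundles $\mathcal L(P_j)$ is stationary, and $\mathcal L(\widetilde N)$ is a lattice. This is automatic if $X=0$.

Conversely, if $E$ has a lattice, a twist of it by a multiple of $\partial$ contains $\mathcal L(P_0)$. It then contains $\mathcal L(\widetilde N)$, which is therefore finitely generated. This proves (i) and (ii).

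For (iii), it suffices to show that every lattice $\mathcal L'$ with homogeneous reduction comes from a good filtration. Shift the filtration so that $\mathcal L'\subset\mathcal L(\widetilde N)$. If the inclusion is strict, the cokernel of the map between the reductions is the transform of a non-zero quotient $C$ of ${\rm gr}_\eta N$. The homogeneous sections of $\widetilde N$ which vanish in $C$ span the Rees module $\widetilde N_1$ of another good filtration, and $\mathcal L'\subset\mathcal L(\widetilde N_1)\subsetneq\mathcal L(\widetilde N)$. We conclude by induction on the colength at the generic point of $\partial$. ∎

In case (iii) we simply say that $N$ is *polystable*. By (i), a holonomic complex $M$ satisfies
$$(\mathcal H^i\mathcal F(M))_\infty=\mathcal F(\mathcal H^iM)_\infty.\tag{2.2.2}$$

**COROLLARY (2.2.3).** — *Regular modules are polystable. Polystability passes to subquotients, and to duals and convolutions in $\mathcal T(G)$.*

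*Proof:* For regular $N$, the equality $d(N)=r(N)$ is the index formula of [Fr-Ka] 1.3, and (1.3.2) gives the filtration. For subquotients, use the induced filtrations, the additivity of $d$ and $r$, and $d\le r$. Finally, $N\mapsto\mathcal F(N)_\infty$ is a tensor functor on $\mathcal T(G)$, so we can take duals and tensor products of lattices. ∎

## 3. Holonomic complexes on abelian varieties

(3.1) Call $F\in D^b_{\rm coh}(A^\natural)$ *constructible* if, for every linear subvariety $Y$, the cohomology sheaves of $F|_Y$ are semistable at infinity and locally free outside finitely many proper linear subvarieties of $Y$.

**PROPOSITION (3.1.1).** — *A coherent complex $M$ on $A$ is holonomic if and only if $\mathcal F(M)$ is constructible.*

Necessity follows from (1.1.1)(i), (1.2.1)(i), (2.2.1)(ii) and (2.2.2). The converse rests on the next lemma.

**LEMMA (3.1.2).** — *A coherent sheaf $E$ on $A^\natural$ which is semistable at infinity is isomorphic, outside a closed subset of codimension at least $2$, to the transform of a holonomic module.*

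*Proof:* Call a coherent $\mathcal D_A$-module $N$ *thin* if ${\rm gr}_\eta N=0$. We claim that $\mathcal F(N)$ is then supported in codimension at least $2$. By (2.2), the closure of its support misses $A'_\eta$. Suppose that the support contains a prime divisor $\Delta$. The bundle $\mathcal O(\overline\Delta)$ is the pull-back of a line bundle on $A'$, twisted by a multiple of $\partial$. Restriction to $A'_\eta$ shows that this line bundle is trivial. So $\Delta$ is the divisor of a regular function on $A^\natural$, contrary to (1.1.1)(iii).

Now use a lattice with homogeneous reduction to extend $E$ to the compactification, and then to a $\mathbb G_m$-equivariant coherent sheaf on the space of $z$-connections. Tensor with the dual kernel and push forward to $A$. After a shift, we obtain a bounded complex $P$ of graded $\mathcal R$-modules with $P/(z-1)=M:=\mathcal F^{-1}(E)$.

The derived reduction $P_0$ of $P$ modulo $z$ is the inverse relative Mukai transform of a coherent complex, hence is coherent. The grading of $P$ is bounded below, so $P$ is coherent by the graded Nakayama lemma. Thus the $\mathcal H^iM$ acquire good filtrations for which ${\rm gr}\,\mathcal H^iM$ is a subquotient of $\mathcal H^iP_0$.

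Over $\eta$, the complex $P_0$ is a sheaf of finite length in degree $0$. So $\mathcal H^iM$ is thin for $i\ne0$, and ${\rm gr}_\eta\mathcal H^0M$ has finite length. Let $N$ be the largest holonomic submodule of $\mathcal H^0M$. By (1.3.1), all components of the characteristic variety of $\mathcal H^0M/N$ have dimension $>\dim A$, so none of them can dominate $\mathfrak a^*$. This quotient is therefore thin, and the claim shows that $N$ has the required property. ∎

(3.2) *Proof of sufficiency in (3.1.1):* Put $\mathsf H=\mathcal F(D^b_{\rm h})$. This is a thick subcategory, stable under tensor product, which contains $\mathcal O_Y$ for every linear $Y$. Let $F$ be constructible. By induction on $\dim A$ and (1.1.1)(i), we have $F\otimes\mathcal O_Y\in\mathsf H$ for every proper linear $Y$.

Apply the lemma to the sheaves $\mathcal H^iF$. By (1.2.1), these sheaves and the resulting transforms are vector bundles on the complement $\Omega$ of some proper linear subvarieties $Y_1,\dots,Y_m$. The isomorphisms of the lemma therefore extend to $\Omega$.

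Let $I_j$ be the ideal of $Y_j$, and put $J_n=I_1^n\otimes\dots\otimes I_m^n$. The normal bundles of the $Y_j$ are trivial. Hence $J_n\in\mathsf H$, and the cone of $J_n\to\mathcal O$ is an iterated extension of objects $\mathcal O_{Y_j}\otimes F'$ with $F'\in\mathsf H$. For coherent complexes, Deligne's formula gives
$${\rm Hom}(F_1|_\Omega,F_2|_\Omega)=\varinjlim{\rm Hom}(F_1\otimes J_n,F_2).$$

By this formula, restrictions to $\Omega$ of objects of $\mathsf H$ are stable under cones, so $F|_\Omega$ is such a restriction. The formula then provides $F_0\in\mathsf H$ and a morphism $F_0\to F$ whose cone $C$ vanishes on $\Omega$. All the $C\otimes\mathcal O_{Y_j}$ lie in $\mathsf H$. For large $n$ the map $C\otimes J_n\to C$ is zero, so $C$ is a direct summand of $C\otimes{\rm Cone}(J_n\to\mathcal O)\in\mathsf H$. Thus $C$ and $F$ lie in $\mathsf H$. ∎

## 4. Holonomic complexes on an arbitrary commutative group

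(4.1) Let $G$ be arbitrary again. A *special subvariety* of $\mathfrak l^*=\mathfrak t^*\times\mathfrak u^*$ is a product $W=\Lambda\times Z$, where $\Lambda$ is an affine subspace whose direction is spanned by characters, and $Z$ is closed and irreducible.

A *generic part* of $W$ is an affine scheme $W^\circ=\Lambda^\circ\times Z^\circ$. Here $Z^\circ$ is a non-empty smooth affine open of $Z$, and $\mathcal O(\Lambda^\circ)=\mathcal O(\Lambda)[\Sigma^{-1}]$, where $\Sigma$ is a finite union of families
$$\Sigma_{\theta,\alpha}=\{\theta-\alpha+n:n\in\mathbb Z\},$$
with $\alpha\in\mathbb C$ and $\theta$ a cocharacter which is not constant on $\Lambda$.

**DEFINITION (4.1.1).** — *A complex $F\in D^b_{\rm coh}(G^\natural)$ is constructible if:*

(C1) *every special $W$ has a generic part such that $F|_{A^\natural\times W^\circ}$ has $\mathcal O$-coherent cohomology;*

(C2) *for every $y\in\mathfrak l^*(\mathbb C)$, the complex $F|_{A^\natural\times\{y\}}$ is constructible in the sense of (3.1).*

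**THEOREM (4.1.2).** — *For every connected commutative algebraic group $G$, the transform $\mathcal F$ restricts to an equivalence between $D^b_{\rm h}(\mathcal D_G)$ and the full subcategory of constructible complexes on $G^\natural$.*

**EXAMPLE (4.1.3).** — Take $G=\mathbb G_m^2$, $R=\mathbb C[s_1,s_2]$ and $f=s_1+\sqrt2s_2$. Consider the cyclic $\mathcal D_G$-module
$$N=\sum_{a,b\in\mathbb Z}R\,(f+a+b\sqrt2)^{-1}\subset K.$$
The denominators are pairwise comaximal, so all stalks of $N$ over $R$ are free of rank one. Thus all its twists have the same cohomology as those of a Dirac module. But $N/R\cong\mathcal D/\mathcal Df$ is not holonomic.

(4.2) We first make the theorem local. Cover $A$ by affine opens $B$ over which $G=B\times L$. The Fourier automorphism of the Weyl algebra identifies $\mathcal D(B\times L)$ with
$$D=\mathcal D(B\times Z\times T),\qquad Z=\mathfrak u^*,$$
and preserves the dimension of modules. The $R$-subalgebra $\mathcal B(B)$ becomes $\mathcal D(B)\otimes\mathcal O(\mathfrak t^*\times Z)$. By (1.1.1)(ii), (1.1.2) and (3.1.1), conditions (C1) and (C2) become the following conditions on a bounded complex $M$ of $D$-modules.

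(a) Every special $W\subset\mathfrak t^*\times Z$ has a generic part such that the cohomology of $M|_{W^\circ}$ is finitely generated over $\mathcal D(B)\otimes\mathcal O(W^\circ)$.

(b) The fibres of $M$ at closed points of $\mathfrak t^*\times Z$ are holonomic on $B$.

From now on $Z$ is any smooth irreducible affine variety, and $K$ is the function field of $\mathfrak t^*\times Z$. Put
$$D_\Sigma^{\rm rel}=\mathcal D(B)\otimes\mathcal O(\mathfrak t^*\times Z)[\Sigma^{-1}].$$
Since $\Sigma$ is stable under $X$, inverting it takes $D$-modules to $D$-modules.

**LEMMA (4.2.1).** — (i) *If $0\ne f\in\mathcal O(\mathfrak t^*\times Z)$, some linear combination of the $X$-translates of $f$ is a non-zero element of $\mathcal O(Z)$.*

(ii) *A $D$-module $N=N[\Sigma^{-1}]$ which is finitely generated over $D^{\rm rel}_\Sigma$ and satisfies $N_K=0$ is zero.*

*Proof:* For (i), take iterated differences. In (ii), the annihilator of $N$ in $\mathcal O(\mathfrak t^*\times Z)$ is non-zero, and it is stable under $X$ and under vector fields on $Z$. By (i) and the simplicity of the $\mathcal D(Z)$-module $\mathcal O(Z)$, it contains $1$. ∎

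**PROPOSITION (4.2.2).** — *Holonomic complexes satisfy* (a) *and* (b).

*Proof:* Restriction to $\Lambda\times Z^\circ$ is an inverse image, followed by a twisted direct image to a quotient torus. It preserves holonomy. This gives (b), and reduces (a) to the case of a cyclic module $N=Dm=D/I$ and of $W=\mathfrak t^*\times Z$.

*Step 1: for some $\Sigma$, the module $N[\Sigma^{-1}]$ is finitely generated over $D_0[\Sigma^{-1}]$, where $D_0=\mathcal D(B\times Z)\otimes\mathcal O(\mathfrak t^*)$.* This is a variant of Sabbah's theorem on Bernstein polynomials [Sa1], and we use the compactness argument of Bieri and Strebel [Bi-St].

Write $D=\bigoplus_{\gamma\in X}D_0t^\gamma$, and identify $X$ with $\mathbb Z^n\subset\mathbb R^n$. For a unit vector $w\in\mathbb R^n$, give $D_0t^\gamma$ the weight $\langle w,\gamma\rangle$. Let $I_w$ be the left ideal spanned by the parts of lowest weight of the elements of $I$. If $D_{\le k}$ is spanned by words of length at most $k$ in homogeneous generators, then
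$$\dim(I_w\cap D_{\le k})\ge\dim(I\cap D_{\le k}).$$
So $D/I_w$ is holonomic.

Choose a non-zero cocharacter $\theta$ vanishing on $X\cap w^\perp$. The derivation $[\theta,\cdot\,]$ is a scalar on each weight space, so right multiplication by $\theta$ is an endomorphism of $D/I_w$. It has a minimal polynomial $b$. The inclusion $b(\theta)\in I_w$ gives a relation
$$b(\theta)m\in\sum_{\gamma\in S}D_0t^\gamma m,$$
where $S$ is finite and $\langle w,\gamma\rangle>0$ on $S$.

By compactness of the sphere, there are finitely many relations $(b_i,\theta_i,S_i)$ and an $\varepsilon>0$ such that every unit vector is at least $\varepsilon$ on some $S_i$. Let $\Sigma$ consist of the integer translates of the linear factors of the $b_i(\theta_i)$. For $\delta\in X$ of large norm, choose $i$ for the vector $-\delta/|\delta|$. Then $|\delta+\gamma|<|\delta|$ for all $\gamma\in S_i$. Multiplying the relation by $t^\delta$ expresses $t^\delta m$ in terms of the $t^{\delta+\gamma}m$ over $D_0[\Sigma^{-1}]$. Step 1 follows by induction on $|\delta|^2$.

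*Step 2.* As in (1.1), $N_K$ is finitely generated over $\mathcal D(B)\otimes K$. Enlarge the generators of Step 1 so that they generate it, and let $P$ be their span over $D^{\rm rel}_\Sigma$. For some non-zero $f\in\mathcal O(W)$, the module $P[1/f]$ is stable under vector fields on $Z$, hence equals $N[\Sigma^{-1}][1/f]$.

Applying the $t^\gamma$, we see that $N[\Sigma^{-1}]$ becomes finitely generated after inverting any translate of $f$. By (4.2.1)(i), finitely many of the corresponding opens cover $\mathfrak t^*\times Z^\circ$, for a suitable $Z^\circ$. This proves (a). ∎

(4.3) Call a bounded complex *ind-holonomic* if its cohomology modules are unions of holonomic submodules. This property is stable under cones and under direct and inverse images. A coherent ind-holonomic complex is holonomic, so the following proposition completes the proof of (4.1.2).

**PROPOSITION (4.3.1).** — *A bounded complex satisfying* (a) *and* (b) *is ind-holonomic.*

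We need two lemmas. We may assume that the cocharacters occurring in $\Sigma$ are primitive.

**LEMMA (4.3.2).** — *If $M|_{\theta=\alpha}$ is ind-holonomic on $B\times Z\times T/\theta(\mathbb G_m)$, then the cone $C$ of $M\to M[\Sigma_{\theta,\alpha}^{-1}]$ is ind-holonomic. In particular, inverting $\Sigma$ preserves ind-holonomy. The same holds with regular holonomic modules throughout.*

*Proof:* Split $T$ so that $\theta=t\partial_t$, and put $H=\mathcal H^iC$. We have $C|_{\theta=\alpha}=M|_{\theta=\alpha}[1]$, so the kernel $H_1$ of $\theta-\alpha$ on $H$ is ind-holonomic. The module $H$ is $\Sigma_{\theta,\alpha}$-torsion, hence is the union of its submodules $\bigoplus_nt^n\ker(\theta-\alpha)^k$. The successive quotients have the form $H'\boxtimes t^\alpha\mathbb C[t^{\pm1}]$ with $H'\subset H_1$. ∎

**LEMMA (4.3.3).** — *Let $N$ be a $D$-module such that $N_K$ is holonomic over $\mathcal D(B)\otimes K$. Then $N$ has a holonomic submodule with generic fibre $N_K$.*

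For $B$ and $Z$ reduced to points, this is in [Lo-Sa].

*Proof:* We may assume that $N$ is finitely generated. The two-sided Ore localization $D_K$ is obtained from $\mathcal D(B)\otimes K$ by $\dim Z+\dim T$ successive extensions of the form $S=S_0[x;\delta]$ or $S=S_0[x^{\pm1};\sigma]$.

At each step, $R{\rm Hom}_S(N_K,S)$ is the fibre of the endomorphism $\varphi\mapsto x\varphi-\varphi x$, respectively $\varphi\mapsto x\varphi x^{-1}-\varphi$, of $R{\rm Hom}_{S_0}(N_K,S)$. On
$${\rm Ext}^j_{S_0}(N_K,S)=\bigoplus_k{\rm Ext}^j_{S_0}(N_K,S_0)\,x^k,$$
this endomorphism raises the top degree in $x$ by exactly one, so it is injective. Each step therefore raises the first degree of non-vanishing of Ext by at least one.

It follows that ${\rm Ext}^j_{D_K}(N_K,D_K)=0$ for $j<\dim(B\times Z\times T)$. Ext commutes with the localization, so (1.3.1) gives $(N/N_h)_K=0$. ∎

*Proof of (4.3.1):* We use induction on $\dim Z+\dim T$. Take a generic part $W^\circ$ of $\mathfrak t^*\times Z$ as in (a), given by $\Sigma$ and $Z^\circ$.

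Stratify $Z\setminus Z^\circ$ by smooth affine varieties. The local cohomology of $M$ along this subset is an iterated extension of direct images of restrictions of $M$ to the strata. It is ind-holonomic by induction, so we may assume that $Z=Z^\circ$.

Likewise, the restrictions $M|_{\theta=\alpha}$ are ind-holonomic by induction. Inverting the families of $\Sigma$ one at a time and using (4.3.2), we find that the cone of $M\to M[\Sigma^{-1}]$ is ind-holonomic.

It remains to treat $N=\mathcal H^iM[\Sigma^{-1}]$. Choose good filtrations over $D^{\rm rel}_\Sigma$ on all these modules. Complex points are dense in $W^\circ$, so generic freeness of the graded modules and (b) show that $N_K$ is holonomic. Let $N_0\subset N$ be given by (4.3.3). By (4.2.1)(ii) we have $N=N_0[\Sigma^{-1}]$, which is ind-holonomic by (4.3.2). ∎

## 5. Regular holonomic complexes on semi-abelian varieties

(5.1) In this section $G$ is semi-abelian. Its invariant forms are logarithmic, so all the connections $\chi\in G'$ are regular. Together with (4.1.2), the next theorem determines the image of $D^b_{\rm rh}(\mathcal D_G)$.

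**THEOREM (5.1.1).** — *A holonomic complex $M$ is regular if and only if, for every quotient $Q$ of $G$ by a connected subgroup and every $\chi\in G'$, the cohomology sheaves of the restriction of $\mathcal F(M)$ to $\chi+Q'$ are polystable at infinity.*

Necessity follows from (1.1.1)(i), (2.2.2) and (2.2.3).

(5.2) For sufficiency we need three lemmas. The second is the main point: it compares a module with its regularization $N_r$ and confines the discrepancy to a subgroup.

**LEMMA (5.2.1).** — *Let $H\subset G$ be a subgroup which is either $\mathbb G_m$ or a simple abelian variety. A polystable module $N$ supported on $H$ is regular.*

*Proof:* The conormal variety of a proper subvariety of $H$ dominates $\mathfrak h^*$ (compare [We]). For $\mathbb G_m$ this is clear. In the abelian case, the Lagrangian property shows that a general fibre of the projection to $\mathfrak h^*$ has constant tangent space, namely the annihilator of the tangent space to the image. Its components are thus translates of proper abelian subvarieties, hence points.

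So every component of the characteristic variety of $N$, other than $T^*_HG$, dominates $\mathfrak g^*$. At a general point of $T_H^*G$, the module $N$ is the direct image of a connection. By (2.2.1)(iii) and (1.3.2), whose criterion is local on the characteristic variety, $N$ is regular at finite distance. For $H=\mathbb G_m$, the index formula [Ma] reads
$$r(N)=d(N)+{\rm irr}_0+{\rm irr}_\infty,$$
so $N$ is also regular at $0$ and $\infty$. ∎

**LEMMA (5.2.2).** — *Let $q:G\to Q$ be a quotient with kernel $H$, and let $N$ be a simple, non-negligible, polystable module. Assume that:*

(i) *$q_+(N\otimes\chi)$ is regular for very general $\chi$;*

(ii) *every simple, non-negligible, polystable module supported on $H$ is regular.*

*Then $N$ is regular.*

*Proof:* With $N_r$ as in (1.3.3), we have $r(N_r)=d(N_r)=d(N)=r(N)>0$. Let $\chi$ be very general. There is a natural morphism
$${\rm DR}^{\rm an}q_+(N\otimes\chi)\longrightarrow Rq_*{\rm DR}^{\rm an}(N\otimes\chi)={\rm DR}^{\rm an}q_+(N_r\otimes\chi).$$
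By (i) and the Riemann–Hilbert correspondence, it comes from an algebraic morphism
$$\varphi:q_+(N\otimes\chi)\longrightarrow q_+(N_r\otimes\chi).$$
In degree $0$, this induces the analytification map
$$H^0(G,N\otimes\chi)\longrightarrow H^0(G^{\rm an},{\rm DR}^{\rm an}(N\otimes\chi))=H^0(G,N_r\otimes\chi).$$
By GAGA on a compactification, the map forgetting supports for ${\rm DR}^{\rm an}(N\otimes\chi)$ factors through this one. The former is bijective, by (1.2.2) for $N_r$. So $H^0(\varphi)$ is surjective, and in particular non-zero.

For holonomic complexes $P_1,P_2$ on $Q$, the group ${\rm Hom}(P_1,P_2)$ is the $H^0$ of $P_1^\vee*P_2$ with support at the origin. By the Künneth formula and duality, forgetting this support gives the induced map $H_c^*(Q,P_1)\to H^*(Q,P_2)$. Apply this to the composite
$$P_1=q_!(N\otimes\chi)\longrightarrow q_+(N\otimes\chi)\xrightarrow{\ \varphi\ }q_+(N_r\otimes\chi)=P_2.$$
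The induced map is non-zero, by (1.2.2) for $N$. Moreover $P_1^\vee*P_2=q_+(C\otimes\chi)$, where $C=N^\vee*N_r$. By base change, the map
$$H^0(G,R\Gamma_HC\otimes\chi)\longrightarrow H^0(G,C\otimes\chi)$$
is therefore non-zero. Since $\chi$ is very general, the image of $\mathcal H^0R\Gamma_HC\to\mathcal H^0C$ is not negligible.

Thus, in $\mathcal T(G)$, the object $N^\vee*N_r$ contains a simple non-negligible module $N'$ supported on $H$. It is polystable by (2.2.3), hence regular by (ii). Rigidity gives a non-zero morphism $N\to N'^\vee*N_r$ in $\mathcal T(G)$. So $N$ is a constituent of a regular complex. ∎

The last lemma extends (1.2.1)(iii). For perverse sheaves, see [Ga-Lo] and [LMW].

**LEMMA (5.2.3).** — *A simple negligible module $N$ is a twist of the inverse image of a simple non-negligible module on $G/H$, for some connected subgroup $H\ne0$.*

*Proof:* It suffices to find a connected $H\neq0$ and a twist of $N$ having a non-zero $\mathfrak h$-invariant section over an $H$-stable open set. Indeed, adjunction and simplicity then make this twist the inverse image of a simple module on $G/H$, and we use induction on $\dim G$.

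If $N_K=0$, then (4.2.2) and (4.2.1)(ii) give a non-zero local section of $\pi_*N$ killed by some $\theta-\alpha$. We take $H=\theta(\mathbb G_m)$.

Otherwise $N_K$ is a non-zero holonomic module of Euler characteristic zero on $A_K$. Apply (1.2.1)(iii) over $\overline K\cong\mathbb C$. We obtain an abelian subvariety $B\ne0$ of $A$ such that some twist of $N_{\overline K}$ has a non-zero submodule coming from $A/B$. Since $N_{\overline K}$ has finite length, the restrictions to $B$ of all such twists form a finite Galois-stable set $\Xi\subset B^\natural(\overline K)$.

Put $G_B=\pi^{-1}(B)$. The closure $Y$ of $\Xi$ in $G_B'=B^\natural\times\mathfrak t^*$ has dimension $\dim T$ and is stable under $X$. Let $C$ be the identity component of the Zariski closure of $X$ in $G_B'$. It surjects onto $\mathfrak t^*$, so the components of $Y$ are cosets of $C$, and $C\to\mathfrak t^*$ is an isogeny. Hence $C$ is affine, and the map $X\to B'$ classifying $G_B$ has finite image. Consequently $G_B$ contains an abelian subvariety $H$ mapping isogenously onto $B$.

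Choose the complement in (1.1) so that it annihilates $\mathfrak h$. Then $\mathfrak b$ acts on $\pi_*N$ through $\mathfrak h$, and restriction $G_B'\to H^\natural$ is the first projection followed by an isogeny. This restriction kills $X$, hence $C$. It follows that $\Xi\subset B^\natural(\mathbb C)$.

After twisting $N$, the module $N_{\overline K}$ therefore has a non-zero $\mathfrak b$-invariant section over a $B$-stable open set defined over $\mathbb C$. Taking such sections commutes with the flat extension $R\to\overline K$, so $N$ has the required section. ∎

*Proof of sufficiency in (5.1.1):* By induction on $\dim G$, all twisted direct images of $M$ to quotients by non-zero connected subgroups are regular. By (2.2.2) and (2.2.3), all constituents of $M$ are polystable.

We first treat the non-negligible constituents. Take $H=\mathbb G_m\subset T$ if $T\ne0$, and a simple abelian subvariety otherwise. Let $q:G\to G/H$. For a holonomic module $N$ and very general $\chi$, the complex $q_+(N\otimes\chi)$ is a module. In the first case, this holds because the generator of $\mathfrak h$ has only countably many eigenvalues on $q_*N$. In the second, it follows from (1.2.1)(ii), since a general translate of $(G/H)^\natural$ meets the jump loci properly.

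So, for a constituent $N$ of $M$, the module $q_+(N\otimes\chi)$ is a subquotient of the cohomology of $q_+(M\otimes\chi)$, and is regular. By (5.2.1) and (5.2.2), all non-negligible constituents are regular.

Suppose that irregular constituents remain. By (5.2.3), each has the form $\chi_1\otimes q_1^*N_1$, with $N_1$ simple, irregular and non-negligible on some $G/H_1$. Choose one whose subgroup, now called $H$, has minimal dimension $h>0$. Twist $M$ so that its $\chi_1$ is trivial, and let $q:G\to G/H$. We compute $q_+M$ modulo the Serre subcategory generated by regular and negligible modules.

Regular constituents contribute nothing. Nor does $\chi_1\otimes q_1^*N_1$, unless $\chi_1\otimes q^*\chi$ is trivial on $H_1$ for very general $\chi\in(G/H)'$. This forces $H_1\subset H$, hence $H_1=H$, and the constituent is then an inverse image $q^*N_2$. Its direct image begins in degree $-h$, with cohomology $N_2$, which is non-zero in the quotient category.

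If $i$ is the least degree in which such a constituent occurs, then $\mathcal H^{i-h}q_+M$ is non-zero in the quotient category. This contradicts the regularity of $q_+M$. ∎

(5.3) For difference systems, the condition for $Q=G$ suffices.

**COROLLARY (5.3.1).** — *Let $E$ be a finite-dimensional vector space over $K=\mathbb C(s_1,\dots,s_n)$, with commuting bijective operators semilinear for the shifts $s_i\mapsto s_i+1$. The following are equivalent:*

(i) *$E\cong N_K$ for a regular holonomic module $N$ on $T=\mathbb G_m^n$;*

(ii) *in some basis, the matrices of these operators have no pole along the hyperplane at infinity, and their values at its generic point are invertible and semisimple.*

*Proof:* Condition (ii) is polystability at infinity, so (i) implies (ii) by (2.2.3).

We show by induction on $n$ that a simple, non-negligible, polystable module $N_1$ is regular. The case $n=1$ is (5.2.1). The matrices of $N_1$ are defined, invertible and semisimple on a dense open $\Omega$ of the hyperplane at infinity, which translations fix pointwise. So if $q:T\to Q$ is a quotient and $\mathbb P(\mathfrak q^*)$ meets $\Omega$, then $q_+(N_1\otimes\chi)$ is a polystable module for very general $\chi$.

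Choose such a $q$ with $Q=\mathbb G_m$ and connected kernel $H$. This gives (5.2.2)(i). Apply the same remark to a polystable module supported on $H$ and to a sufficiently general retraction $T\to H$. It shows that this module is polystable on $H$, so induction gives (5.2.2)(ii). Hence $N_1$ is regular.

Now assume (ii), and let $N\subset E$ be a holonomic submodule spanning $E$, as in (4.3.3). By (4.2.2) and (4.2.1)(ii), inverting a suitable $\Sigma$ kills its negligible constituents. The other constituents are regular. By (4.3.2), $N[\Sigma^{-1}]$ is a union of regular modules, and it contains $N$. ∎

## 6. Regular holonomic complexes: the vector part

(6.1) A holonomic module on the affine line with coordinate $\tau$ is *of exponential type* if it is smooth on $\mathbb G_m$, regular at $0$, and formally isomorphic at $\infty$ to a sum $\bigoplus_c e^{c\tau}\otimes E_c$ with the $E_c$ regular. These are exactly the Fourier transforms of the regular modules on the line ([Ma] Ch. V and XII).

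Let $B$ be a smooth variety and $U$ a vector group of dimension $n\ge1$. The blow-up $\beta$ of $B\times\{0\}$ in $B\times\mathfrak u^*$ is covered by the charts
$$B\times\{\xi_j=1\}\times\mathbb A^1\to B\times\mathfrak u^*,\qquad(b,\xi,\tau)\mapsto(b,\tau\xi).$$
For a holonomic module $E$ on $B\times\mathfrak u^*$, let $\psi_jE$ be the nearby cycles of its pull-back along $\tau=0$. They are defined by the Kashiwara–Malgrange filtration, with all eigenvalues included. Thus $\psi_j$ is an exact functor to holonomic modules on $B\times\mathbb A^{n-1}$.

**THEOREM (6.1.1).** — *Let $M$ be a holonomic complex on $B\times U$, with partial Fourier transform $\widehat M$. Then $M$ is regular if and only if:*

(E) *for every $b\in B$ and every line $\ell\subset\mathfrak u^*$ through $0$, the cohomology modules of $\widehat M|_{\{b\}\times\ell}$ are of exponential type;*

(V) *the complex $\widehat M|_{B\times\{0\}}$ and all the modules $\psi_j\mathcal H^i\widehat M$ are regular.*

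For $B$ a point, this describes $\mathcal F(D^b_{\rm rh}(\mathcal D_U))$. The module $e^{\xi_1/\xi_2}$ satisfies (E) but not (V).

*Proof:* *Reduction to one variable.* We use the Radon transform, following [Br]. The blow-up is a line subbundle of the trivial bundle with fibre $\mathfrak u^*$ over $B\times\mathbb P(\mathfrak u^*)$. Fourier transformation exchanges direct and inverse images under transposed linear maps. So $\beta^!\widehat M=\widehat P$, where $P$ is obtained from $M$ by an inverse image and a direct image. In the same way, $\beta_+\widehat P$ is the transform of a complex obtained from $P$ by such operations.

The cone of $\beta_+\beta^!\widehat M\to\widehat M$ is supported on $B\times\{0\}$ and, by base change, is built from shifts of $\widehat M|_{B\times\{0\}}$. This last complex is the direct image of $M$ to $B$. Thus $M$ is regular if and only if $P$ and $\widehat M|_{B\times\{0\}}$ are.

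We can now work in one chart, with projection $f:Z\times\mathbb A^1\to Z$. For a module $N$ put $\Phi N=\psi_{\tau=0}\widehat N$. By Malgrange's theorem, (E) says that $P$ is regular on every fibre of $f$. We must prove that $P$ is regular if and only if its fibres, $f_+P$, and all the $\Phi\mathcal H^iP$ are regular.

*Necessity.* Only the assertion on $\Phi$ needs proof (compare [Sa2]). Let $i$ and $j$ be the inclusions of $\tau=0$ and of its complement. On the part of $\Phi N$ with eigenvalue $\alpha$, the cone of the nilpotent operator $\tau\partial_\tau-\alpha$ is, up to shift,
$$\mathbb D\,i^!\,\mathbb D\,(\widehat N\otimes j_+\tau^{-\alpha}).$$
The module $j_+\tau^{-\alpha}$ is the transform of a regular module $K_\alpha$. So this cone is a shift of $f_!(N*K_\alpha)$, which is regular if $N$ is. Nilpotence then shows that $\Phi N$ is regular.

*Sufficiency.* Suppose that $P$ has an irregular constituent $N$ which is not an inverse image from $Z$. Choose one for which $Z_1=\overline{f({\rm Supp}\,N)}$ is maximal, and let $z\in Z_1$ be general. Regular constituents and inverse images have regular restrictions to the fibre over $z$. Every other constituent either vanishes near this fibre or is supported over $Z_1$, and the restrictions of the latter all lie in one and the same degree. Since the fibre of $P$ is regular, so is the fibre $N_z$ of $N$. Moreover $\Phi N$ is regular, by exactness.

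A simple module is regular as soon as its restriction to a Zariski open set meeting its support is regular. By Kashiwara's equivalence, we may therefore replace $Z$ by an arbitrarily small smooth open subset of $Z_1$.

Let $N_r$ be as in (1.3.3). General fibres are non-characteristic, so $N_z$ and $N_{r,z}$ have the same analytic de Rham complex. Both are regular, hence they are isomorphic. By generic base change,
$$\mathcal V=\mathcal H^{-1}f_+(\mathbb DN\otimes_{\mathcal O}N_r)$$
is a non-zero connection with fibres ${\rm Hom}(N_z,N_{r,z})$. It comes with an evaluation morphism $N\otimes f^*\mathcal V\to N_r$. Applying $\Phi$ gives a morphism of connections
$$\mathcal V\longrightarrow\mathcal Hom(\Phi N,\Phi N_r).$$

This morphism is injective. Indeed, $\Phi$ commutes with restriction to a general fibre. On regular modules on the line it is exact and kills only the constant modules. Finally, $N_{r,z}\cong N_z$ has no non-zero constant submodule: we have $\mathcal H^{-1}f_+N=0$, because $N$ is simple and is not an inverse image.

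The target is regular, so $\mathcal V$ is regular. The non-zero morphism $N\to N_r\otimes f^*\mathcal V^\vee$ now shows that $N$ is regular, a contradiction.

Thus all irregular constituents of $P$ are inverse images $f^*N'$. For these, $f_+f^*N'=N'[1]$. Computing modulo regular modules, we see that each such $N'$ is a constituent of $f_+P$. Since $f_+P$ is regular, there are none. ∎

(6.2) Let $G$ be arbitrary, with $\dim U=n\ge1$, and put $S=G/U$. Zariski locally on $S$ we have $G=B\times U$. A change of trivialization twists $\widehat M$ by $e^{\langle\xi,c(b)\rangle}$, for a map $c:B\to U$. This preserves (E) and changes neither $\widehat M|_{B\times\{0\}}$ nor the nearby cycles. These objects therefore glue to a complex on $S$ and to modules on $S\times\mathbb A^{n-1}$. Cover $\mathbb A^{n-1}$ by finitely many translates $T_k$ of $\mathbb G_m^{n-1}$.

**COROLLARY (6.2.1).** — *A holonomic complex $M$ on $G$ is regular if and only if it satisfies* (E) *locally on $S$, and the objects*
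$$\widehat M|_{S\times\{0\}},\qquad(\psi_j\mathcal H^i\widehat M)|_{S\times T_k}$$
*satisfy the polystability condition of (5.1.1) on the semi-abelian varieties $S$ and $S\times T_k$.*

*Proof:* Regularity can be checked on a finite Zariski cover. Apply (6.1.1), and then (5.1.1). ∎
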